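\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique continuation at singular points]{Unique continuation at singular points of the no-sign obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve $\Delta u=f\chi_{B_1\setminus\{u=|Du|=0\}}$ with $f>0$ real analytic. We prove that if the volume of $\{u=|Du|=0\}$ vanishes to infinite order at a free boundary point, then $u$ is real analytic near that point. This holds at every point in dimension three, and in all dimensions at every point outside the top stratum of the singular set. It extends to higher dimensions the finite order alternative contained in Sakai's planar theorem.
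\end{abstract}

\maketitle

\section{Introduction}

Let $f>0$ be real analytic in $B_1\subset\R^n$, and let $u\in C^1(B_1)$ solve the no-sign obstacle problem
\begin{equation}\label{PA}
\Delta u=f\chi_{B_1\setminus\Lambda}\ \text{ in } B_1,\qquad \Lambda:=\{u=|Du|=0\}.
\end{equation}
The nonnegative solutions are those of the classical obstacle problem. We write $\Gamma:=\partial\Lambda\cap B_1$ for the free boundary. A point of $\Gamma$ is singular if some blowup there is a quadratic polynomial. For $f\equiv1$, Chen, Feng and Li \cite{CFL} showed that this polynomial is unique.

The blowup says little about the size of $\Lambda$, beyond the fact that its density is zero. In the plane, Sakai \cite{S91,S93} proved much more. Near a singular point either $u$ is analytic, or $\Lambda$ is bounded by arcs with a finite order of contact. His proof uses the Schwarz function, and the result is false for $f\in C^\infty$ by the examples of Schaeffer \cite{Sch}. For $n\ge3$ one may ask whether $\Lambda$ can be an exponentially thin spine, or a chain of extremely small bubbles converging to a point. This is the question we study.

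We say that $0\in\Gamma$ has \emph{infinite order} if
\[
|\Lambda\cap B_r|=O(r^N)\quad\text{as } r\to0,\ \text{ for every } N.
\]
This happens exactly when $u$ has a Taylor expansion of every order at $0$ (Remark \ref{taylor}). We denote the Taylor series by $\hat u$. Its quadratic part $q$ is the blowup. We say that $0$ is \emph{removable} if $u$ is real analytic near $0$. Then $\Lambda=\Gamma$ is a real analytic set of measure zero near $0$.

The top stratum of the singular set consists of the points where $D^2q$ has rank one. There we may assume that $q=\frac12f(0)x_n^2$. We solve $\partial_n\hat u=0$ formally for $x_n=\hat g(x')$ and put $\hat F(x'):=\hat u(x',\hat g(x'))$. Our main results are the following.

\begin{theorem}\label{main}
Suppose $u$ solves \eqref{PA} and $0\in\Gamma$ has infinite order. If $D^2q$ has rank at least two, then $0$ is removable. The same is true in rank one, provided $\hat F$ is zero or has no repeated factor.
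\end{theorem}

\begin{theorem}\label{three}
Suppose $u$ solves \eqref{PA} and $n\le3$. Then every point of infinite order is removable.
\end{theorem}

Thus in $\R^3$ a solution which has a Taylor series at a single free boundary point is analytic near that point. At every other free boundary point $x^0$ we have $\limsup_{r\to0}r^{-N}|\Lambda\cap B_r(x^0)|>0$ for some $N$. As far as we know, both theorems are new also for the classical obstacle problem with $f\equiv1$. One case is left open, namely $n\ge4$, rank one, and $\hat F\neq0$ with a repeated factor.

The main difficulty is that the zero set of $\hat u$ can be arbitrarily singular. Indeed, let $H$ be any real analytic function on $\R^{n-1}$ with $H(0)=0$, and solve $\Delta u=1$ with $u=H^4$ and $\partial_nu=0$ on $\{x_n=0\}$. Then $\Lambda=\{H=x_n=0\}$ near $0$. We deal with this by a resolution of singularities for functions that are analytic up to an error comparable with the volume of $\Lambda$. It gives the following estimate, where $\Phi(x)=c_n|x|^{2-n}$ and $-\Delta\Phi=\delta_0$.

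\begin{lemma}\label{key}
Suppose $n\ge3$, and $0\in\Gamma$ has infinite order and is not removable. Then there is a sequence $r_j\to0$ such that
\[
\sup_{\R^n}\,\Phi*\chi_{\Lambda\cap B_{r_j}}\le|\Lambda\cap B_{r_j}|^{1-o(1)}.
\]
\end{lemma}

This estimate is impossible if $\Lambda$ concentrates near a set of codimension three. Sets of codimension one and two need further arguments.

\begin{remark}
For the basic theory of \eqref{PA} see \cite{CKS,PSU}. In higher dimensions, earlier work on the singular set gives covering manifolds and asymptotic expansions. We refer to \cite{Caf,FS,FRS,FZ} for the classical problem and to \cite{CS,CFL,JS} for the no-sign problem. The closest result is that of Franceschini and Zato\'n \cite{FZ}. They show that if $u\ge0$, then at all singular points outside a set of dimension $n-2$ the function $u$ has a Taylor series, which is a formal square. For analytic $f$ these points fall under the case $\hat F=0$ of Theorem \ref{main}. A unique continuation theorem for the Bernoulli problem, where one of the two touching surfaces is fixed and analytic, is proved in \cite{FSV}.

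Several of our tools are adapted from other subjects. Functions with a prescribed decay of $\db$, and uniqueness theorems for them, are due to Dyn'kin \cite{Dyn} and to Borichev and Volberg \cite{BV}. Lemma \ref{mono} is a variant of the normalization algorithms in \cite{BM,RSW}. The choice of scales is a form of Borel's growth lemma, and the use of positivity in Section \ref{smooth} is modelled on Pringsheim's theorem.
\end{remark}

\section{Proof of Lemma \ref{key}}

For an analytic function, the \L ojasiewicz gradient inequality says that a small nonzero value cannot be almost critical. We split off from $u$ a smooth function $P$ which is almost analytic, and prove this property for $P$ up to an error. It is essential that the error enters almost linearly.

From now on $0$ has infinite order and is not removable. Hence $|\Lambda\cap B_r|>0$ for all $r$, since otherwise $\Delta u=f$ in $B_r$. By adding dummy variables we may assume $n\ge3$. The constants $C,c>0$ may depend on $u$, but not on the index $j$ introduced below, and $o(1)$ refers to $j\to\infty$. Constants in exponents do not depend on the small parameter $\eta$. We write $O(r^\infty)$ for a quantity that is $O(r^N)$ for all $N$. The Taylor series of $H$ at $0$ is $\hat H$. The product $z\cdot z'$ on $\C^n$ is bilinear.

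\subsection{The almost analytic part of $u$}\label{almost}
Fix a small $r_0$ and put $\mu:=f\chi_{\Lambda\cap B_{r_0}}dx$. Then
\[
u=P_0+\Phi*\mu\ \text{ in }B_{r_0},\qquad u=|Du|=0\ \text{ on }\supp\mu,
\]
and $P_0$ is analytic. We call the points of $\supp\mu\setminus\{0\}$ \emph{sources}. Let $\sigma(y):=\log(1/|y|)$, and define
\begin{gather*}
e^{-M(\sigma)}:=\mu\{y:\sigma(y)\ge\sigma\},\qquad \ell(\sigma):=M(\sigma)^{-4},\qquad \ell_y:=\ell(\sigma(y)),\\
\omega(\sigma):=\sup\{e^{-M(\sigma')}:\ \sigma'+2\ell(\sigma')\ge\sigma\}.
\end{gather*}
The function $M$ is continuous and nondecreasing, $M\ge10$, and $M(\sigma)/\sigma\to\infty$. So $\omega(\sigma)\le e^{-M(\sigma-1)}$ decays faster than every exponential. We have $(\ell_y|y|)^{-k}\le C_{k,\eta}e^{\eta M(\sigma(y))}$, and $y\mapsto e^{-M(\sigma(y))}$ pushes $\mu$ forward to Lebesgue measure on an interval. Therefore, for all $k$ and all $\eta\in(0,1)$,
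\begin{equation}\label{basic}
\int_{\{\sigma(y)+2\ell_y\ge\sigma\}}(\ell_y|y|)^{-k}\,d\mu(y)\le C_{k,\eta}\,\omega(\sigma)^{1-\eta}.
\end{equation}

The Lie norm on $\C^n$ is given by $L(a+ib)^2=|a|^2+|b|^2+2|a\wedge b|$. It is a complex norm, and $L(a+ib)\le|a|+|b|$. If $y$ is real and $(z-y)\cdot(z-y)=0$, then $|y|\le L(z)$. By factoring the polynomial $\lambda\mapsto(\lambda z-y)\cdot(\lambda z-y)$, we see that $\Phi(z-y)$ is holomorphic in $\{L(z)<|y|\}$ and bounded there by $c_n(|y|-L(z))^{2-n}$.

Choose smooth $\chi_y:\C^n\to[0,1]$, invariant under conjugation, with $|D^k\chi_y|\le C_k(\ell_y|y|)^{-k}$, such that $\chi_y=1$ for $L\le|y|e^{-2\ell_y}$ and $\chi_y=0$ for $L\ge|y|e^{-\ell_y}$. Define
\[
P(z):=P_0(z)+\int\chi_y(z)\Phi(z-y)\,d\mu(y).
\]
By \eqref{basic}, $P$ is smooth near $0\in\C^n$ and
\begin{equation}\label{dbarP}
|D^k\db P(z)|\le C_{k,\eta}\,\omega\big(\log(1/L(z))\big)^{1-\eta}.
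\end{equation}
For real $x$ we have $u-P=\int(1-\chi_y(x))\Phi(x-y)\,d\mu(y)$. Since $\mu$ has bounded density,
\begin{equation}\label{rough}
|(u-P)(x)|+|D(u-P)(x)|\le C\omega(\sigma(x))^{1/n}.
\end{equation}

\begin{remark}\label{taylor}
By \eqref{rough}, $u$ has the Taylor series $\hat u=\hat P$. Conversely, suppose that a solution has Taylor polynomials $T_N$ of all orders at $0\in\Gamma$. For every test function $\phi$,
\[
\int_\Lambda\phi(x/r)f\,dx=\int\phi(x/r)(f-\Delta T_N)\,dx+O(r^{n+N-1}).
\]
The nondegeneracy estimate $\sup_{B_r}u\ge cr^2$ \cite[Chapter 3]{PSU} gives $T_2\ne0$. So $\Lambda$ misses an open cone near $0$. Taking $\phi$ supported in this cone, we get $\Delta\hat u=\hat f$. A general $\phi$ then shows that $0$ has infinite order.
\end{remark}

\subsection{Scales and weights}\label{scales}
The function $M^{-1/4}$ is bounded and monotone. By the maximal inequality, all $\sigma$ outside a set of finite measure satisfy
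\[
|M(\sigma')^{-1/4}-M(\sigma)^{-1/4}|\le|\sigma'-\sigma|\quad\text{for every }\sigma'.
\]
Choose such points $\sigma_j\to\infty$, and write $M_j=M(\sigma_j)$, $\ell_j=\ell(\sigma_j)$. Then $M(\sigma_j+cM_j^{-1/4})\le2M_j$, and
\begin{equation}\label{good}
\sigma+2\ell(\sigma)\le\max\{\sigma,\sigma_j\}+2\ell_j\quad\text{for all }\sigma.
\end{equation}
Let $a^*:=\liminf_{\sigma\to\infty}\sigma^{-1}\log M(\sigma)\in[0,\infty]$. If $a^*<\infty$, we can also arrange that $M(\sigma_j+1)\le e^{(a^*+o(1))\sigma_j}$.

We will use three kinds of profiles $\Psi$ on $[0,\infty)$:
\[
\frac{s^2}{1+s},\qquad\log\cosh(bs),\qquad\cosh(as)+\cosh(a's)-2,
\]
where $b>0$ and $0<a<a'<a^*$. Each is convex, is comparable to $s^2$ near $0$, and satisfies $\min\{1,s\}\Psi'(s)\le C\Psi(s)$. Dropping the index $j$, we put
\[
\tau_0:=\min_{s>0}\frac{M(\sigma_j+s)}{\Psi(s)},\qquad\psi_0:=\tau_0\Psi,
\]
and we let $s^*$ be a point where the minimum is attained. Then $\tau_0\to\infty$ and $\tau_0\le CM_j^{3/2}$, so that $\tau_0\ell_j\to0$. From \eqref{good} and $M(\sigma_j+s)\ge\psi_0(s)$ we obtain, for $s\ge0$ and small $\eps\ge0$,
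\begin{equation}\label{omega}
\omega\big(\sigma_j+s-\eps\min\{1,s\}\big)\le Ce^{-(1-C\eps-o(1))\psi_0(s)}.
\end{equation}
In the rest of this section $\Psi(s)=s^2/(1+s)$.

\subsection{Resolution of singularities up to an error}
A \emph{chart} consists of variables $\zeta=(v,w)\in\C^{n_1}\times\C^{n_2}$, with $n_1\ge1$, and positive integers $\alpha_1,\dots,\alpha_{n_1}$. Put
\[
\sigma(\zeta):=\sum_i\alpha_i\log\frac1{|v_i|},\qquad d(\zeta):=\operatorname{dist}\big(\zeta,[0,\infty)^{n_1}\times\R^{n_2}\big).
\]
A point is \emph{positive} if it is real and all $v_i>0$. Let $\cC$ be the algebra of germs at $0$ of smooth functions $H$ with $H(\bar\zeta)=\overline{H(\zeta)}$ such that, for some $K$ and in some fixed neighbourhood,
\[
|D^k\db H(\zeta)|\le C_{k,\eta}\,\omega\big(\sigma(\zeta)-Kd(\zeta)\big)^{1-\eta}\quad\text{for all }k\ge0,\ \eta\in(0,1).
\]
For $H\in\cC$ we have $\hat H\in\R[[\zeta]]$. A map $\pi$ between charts is \emph{admissible} if its components lie in $\cC$, $\pi(0)=0$, $\sigma\circ\pi=\sigma$, and $\pi$ sends positive points to positive points. In that case $d\circ\pi\le Cd$.

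By the chain rule, $\cC$ is stable under composition with admissible maps. It is stable under the derivatives $\partial/\partial\zeta_i$ and under restriction to $\{w_i=0\}$. If $H(0)=0$ and $\partial_{w_i}H(0)\ne0$, the solution $w_i=g$ of $H=0$ lies in $\cC$, as one sees by applying $\db$ to the equation. Finally, if $\zeta_i$ divides $\hat H$, then the quotient is the Taylor series of
\[
\int_0^1(\partial_{\zeta_i}H)(\zeta_1,\dots,t\zeta_i,\dots)\,dt.
\]
This function lies in $\cC$, because multiplying $\zeta_i$ by $t$ neither decreases $\sigma$ nor increases $d$.

The class $\cC$ is not quasianalytic, but its flat elements are very small.

\begin{lemma}\label{flat}
Let $R\in\cC$ with $\hat R=0$, and let $\zeta_j\to0$ be positive points with $s_j:=\sigma(\zeta_j)-\sigma_j>0$. Then $|R(\zeta_j)|\le e^{-(1-o(1))\psi_0(s_j)}$.
\end{lemma}

\begin{proof}
The derivatives $\db R$ vanish to infinite order on $\{v_i=0\}$. So each $\partial_{v_i}^kR|_{v_i=0}$ is holomorphic with zero Taylor series, and vanishes. It follows that $|R|\le C_Ne^{-N\sigma(\zeta)}$ for every $N$, in a fixed polydisc.

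Fix $\eta>0$ and then $\eps\ll\eta$. Write $\zeta_j=(v,w)$ and put
\[
v_i(s):=v_ie^{-\lambda_i(s-s_j)},\qquad\lambda_i:=\frac{\log(\eps/v_i)}{\sum_k\alpha_k\log(\eps/v_k)},\qquad\zeta(s):=(v(s),w).
\]
For large $j$ and $\re s\ge0$ we have $|v_i(s)|\le\eps$, $\sigma(\zeta(s))=\sigma_j+\re s$ and $d(\zeta(s))\le C\eps\min\{1,|\im s|\}$. Let
\[
D:=\big\{\re s>\tfrac12\min\{1,|\im s|\}\big\}.
\]
From $\Psi=s-1+(1+s)^{-1}$ one checks that $\re\Psi(s)\le\Psi(\re s)$ in $D$ and $\re\Psi\le0$ on $\partial D$. Consider
\[
H(s):=R(\zeta(s))\,\frac{e^{(1-\eta)\psi_0(s)+s}}{1+s}.
\]
It is bounded in $D$ for each $j$, and it is $o(1)$ on $\partial D$. By \eqref{omega} and the rapid decay of $\omega$, we have $|\db H|\le o(1)e^{-\re s}/|1+s|$. So the Cauchy transform $T$ of $\chi_D\db H$ is uniformly $o(1)$. The Phragm\'en--Lindel\"of principle for the bounded holomorphic function $H-T$ gives $H(s_j)=o(1)$. As $\eta$ is arbitrary, the lemma follows.
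\end{proof}

A formal series is \emph{normal} if it is a monomial times a unit.

\begin{lemma}\label{mono}
Let $H\in\cC$ with $\hat H\ne0$, and let $\zeta_j\to0$ be positive points. After passing to a subsequence, there are an admissible map $\pi$ from a chart of the same dimension and positive points $\zeta_j'\to0$, such that $\pi(\zeta_j')=\zeta_j$ and $\hat H\circ\hat\pi$ is normal.
\end{lemma}

\begin{proof}
All substitutions below are admissible and injective on formal series, and we pass to subsequences freely.

Given two variables, label them so that $\zeta_k/\zeta_i$ tends to a finite limit $c$ along the sequence. If both vanish, take $c=0$. The \emph{blowing-up} of this pair is the substitution $\zeta_k=\zeta_i(c+\zeta_k')$. If $\zeta_k$ is a $w$-variable, so is $\zeta_k'$. If $\zeta_k$ is a $v$-variable, then $\zeta_i$ becomes one, after a change of sign if necessary. In this case $\zeta_k'$ is a $v$-variable when $c=0$. When $c>0$ it is a $w$-variable, and we multiply $\zeta_i$ by a suitable power of $c+\zeta_k'$ so that $\sigma$ is preserved.

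Blowings-up preserve normality. Finitely many of them make one of two given monomials $\zeta^\beta,\zeta^\gamma$ divide the other. Indeed, suppose the largest entry of $\beta-\gamma$ is $A>0$ and the smallest is $-B<0$, and blow up a corresponding pair. One of the two entries becomes $A-B$, and the other is kept or becomes $0$. So either $A+B$ decreases, or the number of entries equal to $A$ or $-B$ does. Hence any finite set of monomials can be totally ordered by divisibility.

We now argue by induction on the dimension. Write $\hat H=\sum v^\beta H_\beta(w)$, and order the finitely many minimal monomials $v^\beta$ with $H_\beta\ne0$. If some $c\ne0$ occurs, then $n_1$ decreases and we start again. Otherwise distinct monomials in $v$ stay distinct, and we reach $\hat H=v^\beta H_1$ with $H_1(0,w)\not\equiv0$. If $n_2=0$ we are done. If not, make a linear change of $w$ and write $\zeta=(\zeta',t)$, where $t$ is the last $w$-variable. We obtain
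\[
\hat H=H_0(\zeta')H_1(\zeta',t),\qquad H_1(0,t)\ \text{of finite order } m,
\]
where $H_0$ and $H_1$ are Taylor series of elements of $\cC$.

We use a second induction, on $m$. For $m=0$ we apply the first induction to $H_0$. For $m\ge1$ we solve $\partial_t^{m-1}H_1=0$ in $\cC$ and translate $t$. This gives
\[
H_1=Ut^m+\sum_{k\le m-2}c_k(\zeta')t^k,\qquad U(0)\ne0,\quad c_k(0)=0.
\]
Apply the first induction to the product of $H_0$ and the nonzero $c_k$. Then all these series are normal, and we are done if every $c_k$ is zero. Otherwise substitute $\zeta_i'\mapsto\pm(\zeta_i')^{m!}$ and order the monomials. We get $c_k=\mathfrak m^{m-k}\tilde c_k$, where $\mathfrak m(\zeta')$ is a nonconstant monomial and some $\tilde c_k(0)\ne0$.

Suppose $|t/\mathfrak m|\to\infty$ along the sequence. After we order $t$ and $\mathfrak m$, the quotient $\mathfrak m/t$ is a series without constant term. So $H_1$ is $t^m$ times a unit, and $\hat H$ is normal. In the remaining case we can substitute $t=\mathfrak m\,(c+t')$, with $t'\to0$ along the sequence. Then $H_1=\mathfrak m^mH_2$, where $H_2(0,t')$ is the value at $X=c+t'$ of
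\[
U(0)X^m+\sum_{k\le m-2}\tilde c_k(0)X^k.
\]
This polynomial has no root of multiplicity $m$. So the order has dropped.
\end{proof}

\subsection{The potential estimate}
The next lemma replaces the sign condition of the classical problem. It finds a point where the potential is large and almost critical.

\begin{lemma}\label{select}
Let $\nu\ge0$ have bounded density and compact support. Given $x_0$ and $\rho>0$, put
\[
\phi(y):=e^{-|y-x_0|/\rho},\qquad U(x):=\int_{B_\rho(x)}\Phi(x-y)\,d\nu(y).
\]
Suppose $U(x_0)\ge C_1\rho^{2-n}\int\phi\,d\nu>0$, where $C_1=C_1(n)$ is large. Then there is $x\in\supp\nu$ such that
\[
\phi(x)U(x)\ge cU(x_0),\qquad\Big|\int_{B_\rho(x)}D\Phi(x-y)\,d\nu(y)\Big|\le\frac C\rho U(x).
\]
\end{lemma}

\begin{proof}
The $C^1$ function $W=\Phi*(\phi\nu)$ attains its maximum at some $x\in\supp\nu$. Thus $W(x)\ge U(x_0)/e$ and $DW(x)=0$. The complement of $B_\rho(x)$ contributes at most $CU(x_0)/C_1$ to $W(x)$ and to $\rho\,DW(x)$. Inside the ball we have $|\phi(y)-\phi(x)|\le C\phi(x)|x-y|/\rho$. Both inequalities follow.
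\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $r=r_j:=e^{-\sigma_j-s^*}$ and $N:=\psi_0(s^*)\ge M_j$, so that $\mu(B_r)=e^{-N}$. Put $r':=re^{N^{-2}}$ and $\rho:=rN^{-6}=e^{-o(N)}$. Since $\psi_0'\le CN^{3/2}$, we have $\psi_0(\sigma(x)-\sigma_j)\ge N-1$ in $B_{r'}$. In particular $\mu(B_{r'})\le Ce^{-N}$. Define $U$ as in Lemma \ref{select} with $\nu=\mu|_{B_{r'}}$. Then $U\le Ce^{-2N/n}$.

By the maximum principle, it suffices to prove that $U\le e^{-(1-o(1))N}$ on $\overline{B_r}$. Suppose instead that $U(x_0)\ge e^{-(1-\eta)N}$ for some $x_0\in\overline{B_r}$, along a subsequence and with $\eta>0$ fixed. Lemma \ref{select} gives $x=x_j\in\supp\mu$ with $U(x)\ge ce^{-(1-\eta)N}$ and $|x-x_0|\le N\rho$. So $B_\rho(x)\subset B_{r'}$. By \eqref{basic} and \eqref{omega}, up to errors of size $e^{-(1-o(1))N}$,
\[
(u-P)(x)=U(x),\qquad D(u-P)(x)=\int_{B_\rho(x)}D\Phi(x-y)\,d\nu(y).
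\]
Since $u(x)=|Du(x)|=0$, we obtain
\begin{equation}\label{crit}
ce^{-(1-\eta)N}\le|P(x_j)|\le Ce^{-2N/n},\qquad|DP(x_j)|\le e^{o(N)}|P(x_j)|.
\end{equation}

In particular $x_j\ne0$, and we may assume that $x_j/|x_j|\to e_n$. Use the coordinates $z=v\,(w,\sqrt{1-w\cdot w})$, which form a chart with $n_1=\alpha_1=1$. There $L(z)\le|v|e^{C|\im w|}$, so $P\in\cC$ by \eqref{dbarP}. By Lemma \ref{mono} we can write $x_j=\pi(\zeta_j)$ and
\[
P\circ\pi=\zeta^\beta V+R,\qquad V,R\in\cC,\quad V(0)\ne0,\quad\hat R=0,\quad\beta\ne0.
\]
By Lemma \ref{flat}, $|R|+|DR|\le e^{-(1-o(1))N}=o(|P(x_j)|)$ at $\zeta=\zeta_j$, where $D$ is the gradient in the real directions. Hence $|\zeta^\beta|$ is comparable to $|P(x_j)|$. Choose $i$ with $\beta_i>0$ and $|\zeta_i|\le|\zeta^\beta|^{1/|\beta|}$, and differentiate in $\zeta_i$. We get
\[
c|P(x_j)|\le|\zeta_i|\big(C|DP(x_j)|+|DR|\big)\le e^{-cN+o(N)}|P(x_j)|
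\]
by \eqref{crit}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $k:=\min\{2,\operatorname{rank}D^2q\}$. Write $x=(x',x'')\in\R^{n-k}\times\R^k$, so that $q=q'(x')+q''(x'')$ with $q''$ nondegenerate. Solve $D_{x''}P=0$ for $x''=g(x')$, and put $F(x'):=P(x',g(x'))$. For $k=1$, $\hat F$ is the series defined in the introduction. If $\hat F\ne0$, we show that $\Lambda$ has too little capacity for Lemma \ref{key} to hold. If $\hat F=0$, we use the positivity of $\mu$.

\subsection{The case $\hat F\ne0$}
Take $r_j$ and $N$ as in the last proof, and let $\eps=e^{-N/(2n)}$. By \eqref{rough}, on $S:=\supp\mu\cap B_{r_j}$ we have
\[
|x''-g(x')|+|F(x')|+|DF(x')|\le\eps.
\]
We claim that $S$ is covered by balls whose radii satisfy $\sum\rho_i^{n-2}\le C\eps^c$.

Let $H$ be smooth near $0\in\R^{n-2}$ with $\hat H\ne0$. Some pure directional derivative of $H$ does not vanish at $0$, so $|\{|H|\le\delta\}|\le C\delta^{c_0}$ near $0$, for some $c_0\in(0,1)$. Hence $\{|H|\le C\delta\}$ meets at most $C\delta^{2-n+c_0}$ cubes of a grid of side $\delta$. For $k=2$ the claim follows with $H=F$.

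Now let $k=1$. We may assume that $F(0,x_{n-1})$ has finite order $m$. By the Malgrange preparation theorem, $F$ is a unit times a monic polynomial in $x_{n-1}$ with smooth coefficients. Let $H$ be its discriminant. Then $|H|\le C\eps$ on $S$, and $\hat H\ne0$ because $\hat F$ has no repeated factor. Put $\eps_0=\eps$ and $\eps_{i+1}=\eps_i^{c_0/4}$. At each point of $S$ there is $i<m$ with
\[
|\partial_{n-1}^iF|\le\eps_i,\qquad|\partial_{n-1}^{i+1}F|\ge\eps_{i+1}.
\]
The points with a given $i$ lie over $C\eps_i^{2-n+c_0}$ cubes of side $\eps_i$. Over each cube, $x_{n-1}$ lies in $C/\eps_{i+1}$ intervals of length $C\eps_i/\eps_{i+1}$. So these points are covered by $C\eps_i^{2-n+c_0/2}$ balls of radius $\eps_i$. This proves the claim.

By Lemma \ref{key}, a ball of radius $\rho_i$ carries at most $\rho_i^{n-2}e^{-(1-o(1))N}$ of the measure $\mu|_{B_{r_j}}$. Thus $e^{-N}\le C\eps^ce^{-(1-o(1))N}$, a contradiction.

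\subsection{A slightly larger weight}\label{larger}
The following notation is used in the rest of the paper. Fix a profile $\Psi$ and a small $\eta>0$. Choose even integers $\tau$ with $\tau/\tau_0\to1+\eta$, and put
\[
\psi:=\tau\Psi,\qquad E:=e^\psi,\qquad s_y:=\sigma(y)-\sigma_j.
\]
Define $s'>0$ by $\psi(s')=\sqrt{M_j}$. Note that $\tau\min\{1,s'\}^2\to\infty$. A source is \emph{inner} if $s_y\ge s'$, and \emph{outer} otherwise. For large $j$,
\begin{equation}\label{large}
M(\sigma_j+s)\ge(1-\eta)\psi(s),\qquad\int_{\rm inner}e^{\psi(s_y)}\,d\mu(y)\ge e^{\eta M_j/2}.
\end{equation}
The second inequality comes from the sources with $s_y\ge s^*$.

For complex $s$ we write $s-s_y=\delta=t+i\theta$. We denote by $\omega_s$ any quantity of the form $\omega(\sigma_j+\re s-o(1)\min\{1,\re s\})$. By \eqref{omega},
\begin{equation}\label{omegas}
\omega_s\le Ce^{-(1-2\eta)\psi(\re s)}.
\end{equation}

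\subsection{The case $\hat F=0$}\label{smooth}
Now $q'=0$, and $\hat u$ and $D\hat u$ vanish on the formal graph $x''=\hat g(x')$. By adding dummy variables we may assume that $m:=n-k\ge3$. Take $\Psi=\log\cosh s$, so that $E=\cosh^\tau s$. We work on the cylinder $\C/i\pi\mathbb Z$, in the domain
\[
D:=\{\sinh(\re s)>|\sin\theta|\}.
\]
There $|E(s)|\le E(\re s)$ and $|\sin\theta|\le2\min\{1,\re s\}$. On $\partial D$ we have $|E|=1$. Put $E_2:=E$ and $E_1:=E'$, so that $|E_k|\le C\tau|E|$ in $D$.

\emph{Step 1: an integral identity.} For $\xi$ in the complexified sphere near $S^{m-1}$ and small $w\in\C^k$, let $e(\xi,w):=(\sqrt{1-w\cdot w}\,\xi,w)$. The function $v^{-2}P(ve(\xi,w))$ is smooth, and equals $q''(w)$ at $v=0$. Let $w=W(v,\xi)=O(v)$ be the zero of its derivative $\partial_w$, and put
\[
G:=v\,e(\xi,W(v,\xi)),\qquad v=e^{-\sigma_j-s}.
\]
Then $G$ is unchanged under $(v,\xi)\mapsto(-v,-\xi)$. For real $\xi$ we have $L(G)\le|v|e^{C|\im v|}$, and hence $|\db_sG|\le C\omega_s^{1-\eta}$ in $D$. By uniqueness in the formal implicit function theorem, the Taylor series of $G$ in $v$ lies on the formal graph. So $P(G)=O(|v|^\infty)$.

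Stokes' theorem now shows that the integral of $E_k\,\db_s[P(G)]$ over $D\times S^{m-1}$ is $O(\tau)$. We have
\[
\db_s[P(G)]=\int\db_s[\chi_y(G)]\,\Phi(G-y)\,d\mu+\Big(\partial P-\int\Phi(\cdot-y)\,\partial\chi_y\,d\mu\Big)(G)\cdot\db_sG.
\]
The definition of $W$ gives $\partial P(G)\cdot\db_sG=0$. So the last term is $O(\omega_s^{2-2\eta})$ by \eqref{basic}, and it contributes $O(\tau)$ by \eqref{omegas}.

If $y$ is outer and $\chi_y(G)\ne1$, then $\psi(\re s)\le(1+o(1))\sqrt{M_j}$ by \eqref{good}. Using \eqref{basic} again, we conclude that
\begin{equation}\label{identity}
\Big|\int_{\rm inner}\mathcal K(y)\,d\mu(y)\Big|\le e^{2\sqrt{M_j}},
\end{equation}
where
\[
\mathcal K(y):=\int_{S^{m-1}}\int_DE_k\,\Phi(G-y)\,\db_s[\chi_y(G)]\,dA(s)\,d\xi.
\]

Call a term \emph{harmless} if it is $O\big((\ell_y|y|)^{-C}e^{(1-c)\psi(s_y)}\big)$. For small $\eta$, such a term has a bounded integral over the inner sources, by the first inequality in \eqref{large}. We will show that, uniformly for inner $y$,
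\begin{equation}\label{kernel}
\mathcal K(y)=(c+o(1))|y|^{2-n}e^{\psi(s_y)}+\text{harmless terms},\qquad c>0.
\end{equation}
Then \eqref{identity} contradicts \eqref{large}.

\emph{Step 2: reduction to a holomorphic integrand.} Put $\lambda:=\min\{1,s_y\}$ and $\kappa:=\psi'(s_y)$. Then $\kappa\lambda\to\infty$ and $\kappa\ell_j\to0$. We have $\chi_y(G)=1$ on
\[
\mathcal R:=\{s\in D:\ t>1/\kappa+e^{-\sigma_j/2}|\sin\theta|\}.
\]
On $D\setminus\mathcal R$ we have $\psi(\re s)\le(1+o(1))\psi(s_y)$, and so $|E\,\db_sG|\le Ce^{4\eta\psi(s_y)}$. By Stokes' theorem on $D\setminus\mathcal R$, up to harmless terms,
\begin{equation}\label{contour}
\mathcal K(y)=\frac1{2i}\int_{\partial\mathcal R}E_k\mathcal A\,ds,\qquad\mathcal A(s):=\int_{S^{m-1}}\Phi(G-y)\,d\xi.
\end{equation}
The closed curve $\partial\mathcal R$ is oriented upwards.

Let $P^y$ be $P_0$ plus the potential of the sources with $\sigma\le\sigma(y)-\lambda/2$. In $\{L(z)<|y|e^{\lambda/4}\}$ it is holomorphic. By \eqref{basic} and \eqref{good}, it differs there from $P$ by $O(|y|^\infty)e^{-c\psi(s_y)}$ in $C^3$. So the construction of Step 1, applied to $P^y$, gives a holomorphic map $G^y$ near the set
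\[
s\in\overline D,\qquad-\lambda/10\le t\le1,\qquad|\im\xi|\le\lambda/10,
\]
and $G^y-G=O(|y|^\infty)e^{-c\psi(s_y)}$ in $C^1$. Since $Du(y)=0$, \eqref{rough} gives a bound of the same form for $y-y^*$, where $y^*:=G^y(s_y,\xi_y)$ and $\xi_y:=y'/|y'|$. On $\partial\mathcal R$ we have $L(G)\le|y|e^{-1/\kappa}$. So we may replace $G,y$ by $G^y,y^*$ in \eqref{contour}, with a harmless error. After an integration by parts if $k=1$, the integrand becomes $E\mathcal B$, where $\mathcal B:=(-\partial_s)^{2-k}\mathcal A$.

\emph{Step 3: moving the contour.} Write $\xi=\xi_y\cos\phi+\vartheta\sin\phi$, with $\vartheta\perp\xi_y$ a real unit vector. The map $G^y/v-(\xi,0)$ has Lipschitz constant $O(|y|)$ in $(s,\xi)$. Since $G^y\cdot G^y=v^2$, it follows that
\begin{equation}\label{Q}
(G^y-y^*)\cdot(G^y-y^*)=4v|y|\Big(\sinh\frac{\delta+i\phi}2\,\sinh\frac{\delta-i\phi}2+\mathcal E\Big),
\end{equation}
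where $|\mathcal E|\le C|y|(|\delta|+|\phi|)^2$ and $|\partial_s\mathcal E|\le C|y|(|\delta|+|\phi|)$.

For $0\le\theta\le\pi/2$, replace the path $\phi\in[0,\pi]$ by $\phi=\varphi+ib(\varphi)$, where $b(\varphi)=\frac1{20}\min\{\varphi,\pi-\varphi,\lambda\}$. For $-\pi/2\le\theta\le0$ use the conjugate path. This does not change $\mathcal A$ on $\mathcal R$, because \eqref{Q} does not vanish during the deformation. On the new path we have $|\delta\pm i\phi|\ge c(|\delta|+\varphi)$ for all $s$ in the larger set
\[
\mathcal R':=\big\{s\in\overline D:\ -\tfrac1{50}\min\{|\theta|,\lambda\}\le t\le1\big\}.
\]
To see this for $\theta\ge0$, only $\delta-i\phi=(t+b)+i(\theta-\varphi)$ with $|\varphi-\theta|\le\theta/10$ needs attention. There $t+b\ge c(|t|+\min\{\theta,\lambda\})\ge c|\delta|$, since $\theta\le C(\lambda+|t|)$ in $D$.

Thus $\mathcal A$ extends holomorphically to $\mathcal R'\setminus\{s_y\}$. The two halves agree on $\theta=0$ and on $\theta=\pm\pi/2$, by uniqueness of analytic continuation. Moreover
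\[
|\mathcal B|\le C|y|^{2-n}\int_0^\pi\frac{\varphi^{m-2}\,d\varphi}{(|\delta|+\varphi)^m}\le\frac{C|y|^{2-n}}{|\delta|}.
\]
Put $\delta=z/\kappa$ with $z>0$ fixed. By \eqref{Q} and dominated convergence, $\kappa^{-1}|y|^{n-2}\mathcal B$ tends to a positive multiple of
\[
\int_0^\infty(-\partial_z)^{2-k}(z^2+\varphi^2)^{\frac{2-n}2}\,\varphi^{m-2}\,d\varphi=\frac{c}z,\qquad c>0.
\]
By Vitali's theorem the convergence extends to the sector $\re z>-|\im z|/50$.

Now move the contour to the left boundary of $\mathcal R'\setminus\{|\delta|<1/\kappa\}$. The part lying on $\partial D$ is harmless. On the part where $t=-\frac1{50}\min\{|\theta|,\lambda\}$ we have $|\delta|\le C\lambda$ and $|E|\le E(s_y)e^{-c\kappa|\delta|}$. Also $E(s_y+z/\kappa)/E(s_y)\to e^z$. Since the integral of $e^z/z$ over a Hankel contour is $2\pi i$, we obtain \eqref{kernel}. This completes the proof of Theorem \ref{main}. \qed

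\section{Proof of Theorem \ref{three}}

By Theorem \ref{main}, we may assume that $n=3$, that $D^2q$ has rank one, and that $\hat F\ne0$. Then $\mu$ concentrates near finitely many arcs, which may be tangent to one another. A thin tube in $\R^3$ has only logarithmically small capacity. So we need a sharper form of Lemma \ref{key}, and for this the function $\sigma$ must be adapted to the arcs.

\subsection{The arcs}
On $\supp\mu$ we have $|x_3-g|+|F|+|DF|=O(|x|^\infty)$. Rotate so that $\hat F(0,x_2)$ has the same order as $\hat F$. By the Newton--Puiseux theorem, for some $p$ the series $\hat F(\pm v^p,x_2)$ is a unit times a product of factors $x_2-\hat a(v)$, with $\hat a=O(v^p)$. Distinct roots differ at a finite order. So every source lies within $O(|x|^\infty)$ of one of the formal arcs given by the real multiple roots. If there is no such root, we are done. We write these distinct arcs as
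\[
\hat\gamma_i(v)=v^p(\xi_i+O(v)),\qquad v\ge0,\quad|\xi_i|=1,\quad\xi_i\perp e_3.
\]
Put $v=e^{-\sigma/p}$, and let a prime denote $d/d\sigma$. We can choose the parametrizations so that, whenever $\xi_i=\xi_k$ and $i\ne k$,
\begin{equation}\label{tree}
B_{ik}:=(\hat\gamma_i'+\hat\gamma_k')\cdot(\hat\gamma_i-\hat\gamma_k)=o(|\hat\gamma_i-\hat\gamma_k|^2)\quad\text{as }v\to0.
\end{equation}
Then $|\hat\gamma_i-\hat\gamma_k|$ is comparable to the distance between the arcs, which is of order $e^{-(1+\beta_{ik})\sigma}$ with $\beta_{ik}>0$.

To obtain \eqref{tree}, add the arcs one at a time. Given a new arc $\hat\gamma_k$, let $\hat\gamma_i$ be an earlier tangent arc with the highest order of contact, if there is one. Parametrize $\hat\gamma_k$ so that $d_1:=\hat\gamma_k-\hat\gamma_i$ is orthogonal to $\hat\gamma_i'$. Then shift its parameter $\sigma$ by $\frac12(1+\beta_{ik})|d_1|^2/|\hat\gamma_i'|^2$. This gives \eqref{tree} for the pair $i,k$. For another earlier tangent arc $\hat\gamma_l$, put $d_2:=\hat\gamma_l-\hat\gamma_i$. Then
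\[
B_{ik}+B_{kl}+B_{li}=d_2'\cdot d_1-d_1'\cdot d_2=o(|d_1|^2+|d_2|^2),
\]
because the leading terms cancel when $d_1$ and $d_2$ have the same order. By the choice of $i$ we have $|d_1|+|d_2|\le C|\hat\gamma_k-\hat\gamma_l|$. So \eqref{tree} holds for $k,l$.

Recall the number $a^*$ from Section \ref{scales}. If $a^*=0$, put $a=a'=0$. If $a^*>0$, replace $p$ by a multiple and choose $a\in\frac1p\mathbb N$ with $0<a<a':=a+\frac1p<a^*$. We require that $2a>a^*$ if $a^*<\infty$, and that $a$ exceeds all $\beta_{ik}$ if $a^*=\infty$.

\subsection{Charts around the arcs}
Fix a large $J$, let $\Gamma_i$ be the truncation of $\hat\gamma_i$ at order $2J$, and put
\[
\pi_i(v,w):=\Gamma_i(v)+v^J\big(w_1\,e_3\times\xi_i+w_2\,e_3\big).
\]
If $r_0$ is small, each source is uniquely of the form $y=\pi_k(v_y,w_y)$, with $v_y>0$ and $w_y$ small and real. We now \emph{redefine} $\sigma(y):=p\log(1/v_y)$, and with it $M,\ell,\omega,\sigma_j$ and $\cC$. The function $\sigma$ has changed by a bounded amount. So $a^*$ is unchanged, and \eqref{basic} and Sections \ref{scales} and \ref{larger} remain valid. We regard $(v,w)$ as a chart with $\alpha_1=p$.

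For complex $z=\pi_i(v,w)$ and a source $y$, write $v=v_ye^{-\delta/p}$, where $\delta=t+i\theta$ and $|\theta|\le\pi p$. Put $Q:=(z-y)\cdot(z-y)$.

\begin{lemma}\label{Qlemma}
There are constants $K_1$ and $K$ such that, for small $v,w,v_y$,
\begin{equation}\label{Qlow}
|Q|\ge c|y|^2\min\{1,t\}\min\{1,t+|\sin\theta|\}
\end{equation}
whenever $t\ge K_1v_y$ or $t\ge Kd(v,w)$.
\end{lemma}

\begin{proof}
Let $r=v_y^p$, let $\phi$ be the angle between $\xi_i$ and $\xi_k$, and put $a_\pm=1-e^{-\delta\pm i\phi}$. We have $(z-y)/r=e^{-\delta}\xi_i-\xi_k+O(v_y)$. Hence
\[
Q/r^2=a_+a_-+O\big(v_y(|a_+|+|a_-|)+v_y^2\big).
\]
Since $|a_\pm|\ge c\min\{1,t\}$ and $|a_+|+|a_-|\ge c|\sin\theta|$, this proves \eqref{Qlow} for $t\ge K_1v_y$.

Suppose now that $Kd(v,w)\le t<K_1v_y$. Then $d(v,w)\ge c(v_y|\theta|+|\im w|)$, so $|\delta|$ is small if $K$ is large. If $\xi_i\ne\xi_k$, then $|Q|\ge cr^2$. If $\xi_i=\xi_k$, put $Y:=(\pi_i(v_y,w)-y)/r$. Then $|Y|\le Cv_y$ and $|\im Y|\le|\im w|$. Also $|\xi_i\cdot Y|\le Cv_y|Y|$, by \eqref{tree} if $i\ne k$, and trivially if $i=k$. We have
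\[
(z-y)/r=Y+(e^{-\delta}-1)(\xi_i+O(v_y)).
\]
If $|\delta|\ge C|Y|$, this gives $|Q|\ge cr^2|\delta|^2$. Otherwise
\[
Q/r^2=\delta^2+|\re Y|^2+O\big(|Y|(v_y|\delta|+|\im w|)\big).
\]
The main term has modulus at least $ct(|\delta|+|\re Y|)$, and it dominates the error for large $K$.
\end{proof}

The set where $t>Kd(v,w)$ is star-shaped in $v$, so $\Phi(z-y)$ is holomorphic there. Choose new cutoffs $\chi_y(v,w)$ as in Section \ref{almost}, equal to $0$ for $t-Kd\le\ell_y$ and to $1$ for $t-Kd\ge2\ell_y$. Then
\[
P_i(v,w):=P_0(z)+\int\chi_y(v,w)\Phi(z-y)\,d\mu(y)
\]
belongs to $\cC$, and its Taylor series is $\hat u\circ\pi_i$.

Recall that $\hat u-\hat F$ is $(x_3-\hat g)^2$ times a unit. Let $m\ge2$ be the multiplicity of $\hat F$ along $\hat\gamma_i$. For large $J$ we get
\[
P_i=v^b(w_1-g_1(v))^mV_1(v,w_1)+v^{2J}(w_2-g_2(v,w_1))^2V_2(v,w)+R,
\]
where $V_1(0)V_2(0)\ne0$ and $\hat R=0$. All these functions can be taken in $\cC$. Indeed, we find $g_2$ by applying the implicit function theorem to $v^{-2J}\partial_{w_2}P_i$, and then $g_1$ by applying it to $v^{-b}\partial_{w_1}^{m-1}[P_i(v,w_1,g_2)]$. Put
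\[
W(v):=\big(g_1(v),g_2(v,g_1(v))\big),\qquad\gamma_i:=\pi_i(v,W(v)).
\]
At a positive point let $\Theta:=|D_wP_i(v,w)|+\sup|D_wR(v,\cdot)|$, the supremum being over small real $w$. Differentiating the normal form gives
\begin{equation}\label{normal}
|w-W(v)|^{m-1}\le Cv^{-C}\Theta,\quad|P_i(v,w)-P_i(v,W(v))|\le C\Theta|w-W(v)|.
\end{equation}

\subsection{The weight}
Take $\Psi=\log\cosh(s/2p)$ if $a^*=0$, and $\Psi=\cosh(as)+\cosh(a's)-2$ otherwise. Let $v=e^{-(\sigma_j+s)/p}$. In both cases $E=e^\psi$ is a Laurent series in $v$ with nonnegative coefficients. For a small $c$, the set
\[
D:=\{\re s>c|\theta|,\ |\theta|\le\pi p\}
\]
corresponds to a punctured Jordan domain around $v=0$, and $|E|\le1$ on its boundary $\partial D$. Put $\kappa(s):=\tau e^{a's}$. For $s\ge0$ we have $c\psi'\le\kappa\le C(\tau+\psi)$. In particular $\kappa(s_y)\le1/\ell_y$ for inner $y$.

Let $h$ be Lipschitz in $v$, with $|h|=O(|v|^\infty)$ and $|\db h|\le C\omega_s^{1/2}$. Then the Cauchy--Pompeiu formula
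\begin{equation}\label{CP}
(hE)(v_1)=\frac1{2\pi i}\int_{\partial D}\frac{hE\,dv}{v-v_1}-\frac1\pi\int_D\frac{E\,\partial_{\bar v}h}{v-v_1}\,dA(v)
\end{equation}
holds. To see this, replace $E$ by the partial sums of its Laurent series, which are bounded by $E(\re s)$, and use dominated convergence.

Apply this to $h=H(v,w)$, where $H\in\cC$, $\hat H=0$ and $w$ is real, with $\tau$ replaced by an even integer asymptotic to $(1-4\eta)\tau$. The last integral is then bounded, by \eqref{omegas}. The other term is holomorphic, so the maximum principle gives
\begin{equation}\label{flat3}
|H(v,w)|\le C\min\{1,|E(s)|^{-(1-5\eta)}\}\quad\text{in }D.
\end{equation}
At a source $y=\pi_i(v_y,w_y)$ we have $|D_wP_i|\le C\omega(\sigma(y))^{1/3}$, as in \eqref{rough}. By \eqref{normal}, \eqref{flat3} and $D_wR=O(v^\infty)$, every inner source therefore satisfies
\begin{equation}\label{tube}
|w_y-W(v_y)|\le Ce^{-c\psi(s_y)}.
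\end{equation}

For inner $y$ write $\kappa=\kappa(s_y)$, and put
\[
b_y(\theta):=\frac1\kappa+\min\Big\{\frac a2\theta^2,\ K_1v_y\Big\}.
\]
The next lemma says that along the arcs we can cut off a source before the weight starts to increase. It is the reason for \eqref{tree} and for the choice of $a$.

\begin{lemma}\label{sharp}
Let $y$ be inner and $j$ large. Then \eqref{Qlow} holds for $z=\gamma_i(s)$ whenever $t\ge b_y(\theta)$. If $b_y(\theta)\le t\le b_y(\theta)+1/\kappa$, then $|E(s)|\le CE(s_y)$.
\end{lemma}

\begin{proof}
If $a^*<\infty$, then $\tau\le CM(\sigma_j+1)$ gives
\begin{equation}\label{kappa}
\kappa\le e^{(a^*+o(1))\sigma(y)}.
\end{equation}
So if $a^*=0$, then $1/\kappa\ge K_1v_y$. Both statements follow from Lemma \ref{Qlemma} and $|E(s)|\le E(\re s)$.

Let $a^*>0$. Since $|\psi'(s)|\le C\kappa(\re s)$, the second statement follows if $\re\Psi(s)\le\Psi(s_y)$ for $t=b_y(\theta)-1/\kappa$. For $a'|\theta|\le\pi/2$ this holds term by term, because $\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$. For the other $\theta$ we have $2-\cos a\theta-\cos a'\theta\ge c$. Hence
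\[
\re\Psi(s)-\Psi(s_y)\le Cv_ye^{a's_y}-ce^{as_y}=(Ce^{-\sigma_j/p}-c)e^{as_y}<0.
\]

For the first statement we may assume that $t<K_1v_y$. Then $t\ge1/\kappa+a\theta^2/2$ and $\delta=o(1)$. Let $y$ lie near $\gamma_k$. If $\xi_i\ne\xi_k$, then $|Q|\ge c|y|^2$. If $i=k$, then $|y-\gamma_i(s_y)|=o(|y|/\kappa)$ by \eqref{tube}, so $|Q|\ge c|y|^2|\delta|^2$.

In the remaining case put $\beta=\beta_{ik}$ and $\varrho:=|\gamma_i(s_y)-y|/|\gamma_i'(s_y)|$, which is comparable to $e^{-\beta\sigma(y)}$. Unless $|\delta|$ is comparable to $\varrho$, we again have $|Q|\ge c|y|^2|\delta|^2$. If it is, we use Taylor's formula at $s_y$. There $\gamma_i''=-\gamma_i'+o(|y|)$, and for large $J$ condition \eqref{tree} gives
\[
2\gamma_i'\cdot(\gamma_i-y)=-(1+\beta+o(1))|\gamma_i-y|^2.
\]
Therefore
\begin{align*}
Q/|\gamma_i'(s_y)|^2&=\varrho^2+\delta^2-(1+\beta)\varrho^2\delta-\delta^3+o(\varrho^3)\\
&=(1-\delta)\Big[\big(\delta-\tfrac\beta2\varrho^2\big)^2+\varrho^2\Big]+o(\varrho^3).
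\end{align*}
The distance from $\delta$ to the points $\frac\beta2\varrho^2\pm i\varrho$ is at least $c(t+\varrho^2)$. If $\beta<a$, this follows from $t\ge a\theta^2/2$. If $\beta\ge a$, then $2\beta>a^*$, so $\varrho^2=o(1/\kappa)$ by \eqref{kappa}, and it follows from $t\ge1/\kappa$. Thus $|Q|\ge c|y|^2\varrho\,t$, which is \eqref{Qlow}.
\end{proof}

\subsection{A linear estimate along the arcs}
For $s\ge s'$ put
\[
\lambda(s):=(M_j+\psi(s))^{-4},\quad\rho(s):=\lambda(s)e^{-\sigma_j-s},\quad\Pi(s):=e^{\psi(s)-s/2p}.
\]
These functions and $\kappa$ change by bounded factors on intervals of length $C/\kappa$, and $\lambda\kappa\to0$. Define the weighted line density
\[
X:=\sup_{s\ge s'}\kappa(s)^{1/2}\,\Pi(s)\,\frac{\mathfrak m(s)}{\rho(s)},\qquad\mathfrak m(s):=\mu\{s\le s_y\le s+\lambda(s)\}.
\]
It is finite, because $M(\sigma_j+s)/\Psi(s)\to\infty$ as $s\to\infty$. Summing over consecutive intervals and using \eqref{large}, we get $X\ge ce^{\eta M_j/2}$.

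Fix $i$. For inner $y$, let $\tilde\chi_y(s)$ be $0$ for $t\le b_y(\theta)$, $1$ for $t\ge b_y(\theta)+1/\kappa$, and linear in $t$ in between. For outer $y$, let $\tilde\chi_y(s):=\chi_y(v,W(v))$. By Lemma \ref{sharp} we can define
\[
h(s):=P_0(\gamma_i)+\int\tilde\chi_y(s)\Phi(\gamma_i-y)\,d\mu(y).
\]

\begin{lemma}\label{linear}
For real $s_1\ge s'$ we have $|h(s_1)|\le CX/\Pi(s_1)$.
\end{lemma}

\begin{proof}
Let $s\in D$. The old and new cutoffs agree unless $s_y\ge\re s-o(1)\min\{1,\re s\}$. So \eqref{basic} gives $h=P_i(v,W(v))+O(\omega_s^{1-\eta})=O(|v|^\infty)$. For the same reason,
\[
\db h=\int\db\tilde\chi_y\,\Phi(\gamma_i-y)\,d\mu+\Big(\partial_wP_i(v,W(v))+O(\omega_s^{1-\eta})\Big)\cdot\db W.
\]
We use \eqref{CP}. In the variable $s$, its kernel is bounded by $C|v|/|v-v_1|$.

The function $\partial_wP_i(v,W(v))$ lies in $\cC$ and has zero Taylor series. So by \eqref{flat3} and \eqref{omegas}, the last term times $E$ is $O(\omega_s^{1/4})$. The outer sources contribute only where $\psi(\re s)\le(1+o(1))\sqrt{M_j}$. These terms and the boundary integral contribute at most $e^{2\sqrt{M_j}}\le X$ to $|hE|(s_1)$.

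Now fix $s$ and consider the inner sources with $\db\tilde\chi_y(s)\ne0$. The function $s_y\mapsto s_y+b_y(\theta)$ has slope $1+o(1)$, so their values $s_y$ lie in an interval of length $C/\kappa$. Their total mass is thus at most $CX|y|\kappa^{-3/2}/\Pi(s_y)$. For each of them Lemma \ref{sharp} gives
\[
|\db\tilde\chi_y|\,|\Phi(\gamma_i-y)|\le C\kappa^{3/2}|y|^{-1}|\sin\theta|^{-1/2},\qquad|E(s)|\le CE(s_y).
\]
So they contribute at most $CXe^{\re s/2p}|\sin\theta|^{-1/2}$ to $|E\,\db h|$. We conclude that
\[
\Pi(s_1)|h(s_1)|\le X+CX\int\frac{|vv_1|^{1/2}}{|v-v_1|}\,\frac{dA(s)}{|\sin\theta|^{1/2}}\le CX.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Choose $s_0\ge s'$ at which the quantity defining $X$ is at least $X/2$. Let $N=\psi(s_0)$, and let $\kappa,\lambda,\rho,\Pi,\mathfrak m$ denote the values at $s_0$. Since $X\ge2$ and $\mathfrak m\le e^{-M(\sigma_j+s_0)}$, we have $N\ge M(\sigma_j+s_0)/2$ for large $j$. Therefore
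\[
N\ge M_j/2,\qquad\kappa\le CN^{3/2},\qquad\rho=e^{-o(N)}.
\]
Let $\nu$ be the restriction of $\mu$ to $\{|s_y-s_0|\le1/\kappa\}$, and define $U$ as in Lemma \ref{select}. Since $\mu$ has bounded density, \eqref{large} gives $U\le e^{-N/2}$.

Let $\nu_0$ be the restriction of $\mu$ to $\{s_0\le s_y\le s_0+\lambda\}$, which has mass $\mathfrak m$. By \eqref{tube}, for $e^{-cN}\rho\le l\le\rho$ its support is covered by $C\rho/l$ sets of diameter $l$. The Cauchy--Schwarz inequality gives $(\nu_0\times\nu_0)\{|x-y|\le l\}\ge c\,\mathfrak m^2l/\rho$. Integrating against $dl/l^2$, we find $x_0\in\supp\nu_0$ with
\[
U(x_0)\ge cN\mathfrak m/\rho.
\]

By \eqref{Qlow} at positive points, two sources at distance $l|y|$, with $l$ small, have values of $s_y$ that differ by at most $Cl$. By the choice of $s_0$, every interval of length $\lambda$ carries at most $C\mathfrak m$ of $\nu$. Hence $\int e^{-|y-x_0|/\rho}d\nu\le C\mathfrak m$, and Lemma \ref{select} applies. It gives a source $x=\pi_i(v_1,w)$ with
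\begin{equation}\label{Ubig}
U(x)\ge cN\mathfrak m/\rho\ge cN^{1/4}X/\Pi\ge e^{-N}
\end{equation}
and $|x-x_0|\le N\rho$. So $s_1:=s_x$ satisfies $|s_1-s_0|=o(1/\kappa)$. On $B_\rho(x)$ we have $\nu=\mu$, and $\tilde\chi_y(s_1)=0$ for all sources there.

For real $w'$ and $z=\pi_i(v_1,w')$, put
\[
P^\sharp(w'):=P_0(z)+\int\tilde\chi_y(s_1)\Phi(z-y)\,d\mu(y).
\]
Then $P^\sharp(W(v_1))=h(s_1)$. Since $\mu\ge0$,
\begin{equation}\label{last}
0=u(x)\ge P^\sharp(w)+U(x).
\end{equation}
By \eqref{basic}, $P^\sharp$ differs from $P_i(v_1,\cdot)$ by at most $e^{-(1-C\eta)N}\le e^{C\eta N}U(x)$ in $C^1$. From $Du(x)=0$ and Lemma \ref{select} we get $|DP^\sharp(w)|\le e^{C\eta N}U(x)$. Together with \eqref{flat3}, this gives $\Theta\le e^{C\eta N}U(x)$. By \eqref{normal} and \eqref{tube},
\[
|P^\sharp(w)-h(s_1)|\le e^{C\eta N-cN}U(x)\le\tfrac12U(x),
\]
provided $\eta$ was chosen small enough. Now \eqref{last} and Lemma \ref{linear} give
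\[
U(x)\le2|h(s_1)|\le CX/\Pi.
\]
This contradicts \eqref{Ubig} for large $j$. Hence $0$ is removable.
\end{proof}

\end{document}
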